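\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\df}{\operatorname{def}}
\newcommand{\val}{\operatorname{val}}

\title{The List Edge-Coloring Conjecture for\\ All Large Complete Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The List Edge-Coloring Conjecture says that the list chromatic index of a
graph equals its chromatic index. For complete graphs of even order, the
known infinite families were $K_{p+1}$, $K_{p-1}$ and $K_{2p}$ with $p$
prime. We show that
\[
 \chi'_\ell(K_n)=n-1
\]
for every sufficiently large even $n$. More generally, there is $\eps>0$
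such that the conjecture holds for every regular graph of large order $n$
and degree at least $(1-\eps)n$. The proof divides list assignments into
three kinds. One kind leaves room for a probabilistic argument. The other
two may leave no room at all, and are handled by exact counts and Galvin's
kernel method.
\end{abstract}

\section{Introduction}

Write $\chi'(G)$ for the chromatic index of a graph $G$, and
$\chi'_\ell(G)$ for the least $k$ such that $G$ has a proper edge coloring
from any lists of size $k$. According to the List Edge-Coloring Conjecture,
the two numbers always agree. Galvin \cite{Galvin} established the
bipartite case, and Kahn \cite{Kahn} showed that they agree asymptotically
for simple graphs of large maximum degree. The bound
$\chi'_\ell(K_n)\le n$ of H\"aggkvist and Janssen \cite{HJ} is exact for
odd $n$. For even $n$ it exceeds the conjectured value by one.

This last color has been saved at three infinite families of orders. For
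odd primes $p$, Schauz \cite{Schauz} treated $K_{p+1}$, and Jafari
\cite{Jafari} recently treated $K_{p-1}$ and $K_{2p}$. Both show by a
congruence that an Alon--Tarsi coefficient \cite{AT} is nonzero, and so
also obtain the online version of the conjecture. These orders have density
zero. We remove the arithmetic condition.

\begin{theorem}\label{thm:complete}
For every sufficiently large even $n$,
\[
 \chi'_\ell(K_n)=\chi'(K_n)=n-1.
\]
\end{theorem}

This is a special case of the following result.

\begin{theorem}\label{thm:main}
There are $\eps>0$ and $n_0$ with the following property. If $G$ is a
simple $N$-regular graph on $n\ge n_0$ vertices and $N\ge(1-\eps)n$, then
\[
 \chi'_\ell(G)=\chi'(G)=
 \begin{cases}N,&n\text{ even},\\ N+1,&n\text{ odd}.\end{cases}
\]
\end{theorem}

In particular, when $n$ is large and even, any $r\le\eps n-1$ disjoint
perfect matchings may be deleted from $K_n$. The deletion results of
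\cite{Jafari} concern one matching at prime-indexed orders and a cyclic
family at order $2p$. Our theorems are about ordinary lists. They do not
give the online version, and we do not compute $n_0$.

Two list assignments of size $n-1$ on $K_n$ show why exact counting is
needed. On the vertex set $\{1,\dots,n\}$, take
\[
 L(uv)=\{0,1,\dots,n\}\sm\{u,v\}
 \qquad\text{or}\qquad
 L(uv)=C\cup Q_u\cup Q_v,
\]
where $C,Q_1,\dots,Q_n$ are disjoint, $|Q_v|=q$ and $|C|=n-1-2q$. In both
examples the largest matchings available to the colors have total size
exactly $\binom n2$. Thus no color can be wasted. We show that every list
assignment is close to identical lists, as in the first example, or
resembles the second example, or has linear slack at many vertices.

Several ingredients come from earlier work. Lemma~\ref{lem:rank} is
Galvin's argument. Reserving edges and colors to finish an approximate
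coloring is a standard form of absorption. The completion step rests on a
Latin square theorem of Andr\'en, Casselgren and Markstr\"om \cite{ACM}, and
the quadrangulations by which we reduce to it are similar to the
transformers of Barber, K\"uhn, Lo and Osthus \cite{BKLO}. Casselgren and
Pham \cite{CP} earlier studied the related problem of extending a sparse
precoloring of $K_n$ while avoiding sparse forbidden lists.

Section~2 fixes the tools and the three cases, and Section~3 proves the
completion result. Sections~4, 5 and~6 treat the three cases for even $n$.
Section~7 deduces the case of odd $n$.

\section{Ranks and the three cases}

We write $a\ll b$ to mean that $a$ is chosen sufficiently small in terms of
$b$. Constants in $O(\cdot)$ are absolute, and immaterial rounding is
ignored. ``Concentration'' refers to the Chernoff bound or the bounded
differences inequality, for independent choices or a random permutation,
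followed by a union bound. Partial colorings are always proper and respect
the lists. In greedy arguments we often forbid objects that have already
been chosen $x$ times. If $t$ choices are made in all, this forbids at most
$t/x$ objects.

\begin{lemma}[ranks]\label{lem:rank}
Let $H$ be a bipartite graph with lists $L(e)$. Suppose that the edges at
each vertex $v$ have distinct nonnegative integer ranks $r_v(e)$, and that
\[
 r_u(e)+r_v(e)<|L(e)|\qquad\text{for each edge }e=uv.
\]
Then $H$ is $L$-colorable. Moreover, the colors can be processed one at a
time, each going to a maximal matching of the uncolored edges to which it
is offered. We may decide during the process to withhold from $e$ up to
$|L(e)|-1-r_u(e)-r_v(e)$ of its colors.
\end{lemma}

\begin{proof}
Give each color to a stable matching \cite{GS} of the uncolored edges to
which it is offered, smaller ranks being preferred. Whenever $e$ is offered
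a color and does not receive it, an edge of smaller rank at $u$ or $v$ is
colored. This happens at most $r_u(e)+r_v(e)$ times.
\end{proof}

\begin{theorem}[known results]\label{thm:known}
The following statements hold.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item \cite{BKW} A bipartite graph is $L$-colorable if
$|L(uv)|\ge\max\{d(u),d(v)\}$ for every edge.
\item \cite{Kahn,DP} Let $1/D\ll\eta$. A simple graph is $L$-colorable if
every list has at least $(1+\eta)D$ colors and each color lies in at most
$D$ lists at each vertex.
\item \cite{Haxell} If the vertices of a graph of maximum degree $\Delta$
are partitioned into nonempty groups of size at least $2\Delta$, then some
independent set meets every group.
\item \cite{ACM} There is $\alpha_0>0$ with the following property. Take a
partial Latin square of order $m$ in which each row, column and symbol is
used at most $\alpha_0m$ times. In each empty cell forbid at most
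$\alpha_0m$ symbols, each symbol being forbidden at most $\alpha_0m$ times
in any row or column. Then some completion uses no forbidden entry.
\item \cite{CH} A simple regular graph of even order $n$ and degree at
least $6n/7$ has a one-factorization.
\end{enumerate}
\end{theorem}

The form stated in (b) is the bipartite hypergraph matching theorem of
\cite{DP}, applied to the triples $\{uv,(u,c),(v,c)\}$ with $c\in L(uv)$.
We also use two consequences of Hall's theorem for a bipartite graph with
parts $X,Y$.
\begin{enumerate}[label=(H\arabic*),nosep]
\item If $|X|\le|Y|$ and every vertex has at most $|Y|/2$ nonneighbors in
the other part, then $X$ can be matched into $Y$.
\item If $|X|=|Y|$, all degrees are at least $t$, and any two $t$-sets in
opposite parts span an edge, then there is a perfect matching.
\end{enumerate}

Fix constants
\[
 1/n\ll\eps\ll\beta\ll\delta\ll\gamma\ll\kappa\ll1.
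\]
In Sections~4--6, $n$ is even, $G$ is $N$-regular with $N\ge(1-\eps)n$, and
every list has exactly $N$ colors. Each of these sections inserts its own
constants into the hierarchy and has its own further notation.

A \emph{token} is a pair $(uv,c)$ with $c\in L(uv)$. Its \emph{slots} are
$(u,c)$ and $(v,c)$. Let $\lambda(v,c)$ be the proportion of edges at $v$
whose lists contain $c$, so that $\sum_c\lambda(v,c)=N$. Put
\[
 H_c=\{v:\lambda(v,c)>1-\delta\}.
\]
A color is \emph{popular} if $|H_c|\ge(1-\gamma)n$, and \emph{mixed} if
$\gamma n\le|H_c|<(1-\gamma)n$. A token $(uv,c)$ is \emph{light} if
$u,v\notin H_c$. The three cases are as follows.
\begin{enumerate}[label=\Roman*.,nosep]
\item There are at least $(1-\kappa)n$ popular colors.
\item There are at least $\beta n$ mixed colors, or at least $\beta n^3$
light tokens.
\item Neither I nor II holds.
\end{enumerate}

\section{Completion from palettes}

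\begin{proposition}[completion]\label{prop:completion}
Let $1/m\ll\alpha\ll1$. Let $F$ be a graph on $2m$ vertices and $P$ a set
of at most $2m$ colors. Suppose that palettes $E_v\subseteq P$ and lists
$L(uv)\subseteq E_u\cap E_v$ satisfy the following conditions.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $|E_v|=d(v)\ge(2-\alpha)m$ for every $v$.
\item The number of palettes containing any color of $P$ is even and at
least $(2-\alpha)m$.
\item Every list misses at most $\alpha m$ colors of $P$, and each
$c\in E_v$ is missed by at most $\alpha m$ lists at $v$.
\end{enumerate}
Then $F$ is $L$-colorable.
\end{proposition}

\begin{proof}
Split the vertices into $m$-sets $A,B$, and write $P=P_1\sqcup P_2$ with
$|P_2|=m$. Edges within $A$ or within $B$ are \emph{inner} edges. The
\emph{current palette} of $v$ consists of the colors of $E_v$ unused at $v$.

\emph{The colors of $P_1$.} Label each of $A,B$ randomly by $\mathbb Z_m$,
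and regard $P_1$ as a subset of $\mathbb Z_m$. Give an inner edge $xy$ the
color $x+y$ if this is in $P_1\cap L(xy)$. By concentration, each color of
$P_1$ remains in $O(\alpha m)$ current palettes. Each vertex retains
$O(\alpha m)$ colors of $P_1$ and $O(\alpha m)$ uncolored inner edges.

By (ii), the vertices retaining a color $c\in P_1$ can be paired. For a pair
$x,x'\in A$, uncolor an edge $bb'\subset B$ of color $c$ and give $c$ to
$xb,x'b'$. Pairs in $B$ are symmetric. For $x\in A$ and $x'\in B$, uncolor
edges $aa'\subset A$ and $bb'\subset B$ of color $c$, and give $c$ to
$xb,b'a,a'x'$. By (iii), these switches can be chosen greedily with each
vertex in $O(\sqrt\alpha\,m)$ of them. No current palette now meets $P_1$.

\emph{The inner edges.} Color the remaining inner edges greedily from
$P_2$, using each color at most $\alpha^{1/4}m$ times. For $c\in P_2$, let
$t_c$ be the number of current palettes containing $c$ in $A$, minus the
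number in $B$. Each $t_c$ is even. Also $\sum t_c=0$, because the uncolored
graph is bipartite and its degrees are the current palette sizes.

If $t_c>0>t_{c'}$, take edges $xx'\subset A$ and $yy'\subset B$ with the
same color $a\in P_1$. Recolor them with $c$ and $c'$, and give $a$ to $xy$
and $x'y'$. This decreases $\sum|t_c|$, so $O(\alpha^{1/4}m^2)$ steps
suffice. We forbid vertices that have been in $\alpha^{1/8}m$ steps. Among
the $\Omega(m^3)$ choices of $(a,xx',yy')$, only $O(\alpha^{1/8}m^3)$ are
then illegal. Thus we can make every $t_c$ zero.

\emph{A partial Latin square.} Let $J$ consist of the pairs in $A\times B$
that are not uncolored edges. Let $X_v$ be the complement in $P_2$ of the
current palette of $v$. Then $|X_v|=d_J(v)=O(\alpha^{1/8}m)$. For each
$c\in P_2$, match the vertices of $A$ with $c\in X_v$ to those of $B$, and
label these $O(\alpha^{1/4}m)$ pairs by $c$. This gives a multigraph $J'$
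with the same degrees as $J$. Decompose $J\cup J'$ into closed trails
alternating between $J$ and $J'$. For a trail of length two, write the
label of its $J'$-edge in the cell of its $J$-edge.

For a trail $v_1\cdots v_{2\ell}$ with $\ell\ge2$, choose vertices
$w_1,\dots,w_{2\ell}$, with $w_i$ on the side opposite to $v_i$. The pairs
\[
 v_iw_i,\qquad w_iw_{i+1},\qquad w_iw_{2\ell+1-i}\quad(2\le i\le\ell-1)
\]
quadrangulate an abstract disc bounded by the trail. Orient the disc so
that its boundary traverses the $J$-edges from $A$ to $B$. A face on a
$J'$-edge receives the label of that edge as its color, and every other
face will receive a new color from $P_2$. Each face \emph{writes} its color
in the cells of its two sides traversed from $A$ to $B$. It \emph{colors}
its other two sides, except for a side in $J'$. Every interior edge is thus
written once and colored once.

We require the interior edges of all discs to be distinct uncolored edges,
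colored from their lists. We also require the colors of the faces at a
vertex to be distinct and to lie in its current palette, except for a label
at an end of its own $J'$-edge. Choose all the $w_i$ greedily, and then the
new colors, using no vertex or color more than $\alpha^{1/16}m$ times. Each
choice has a bounded number of constraints, each excluding
$O(\alpha^{1/16}m)$ candidates. So the requirements can be met.

The written symbols form a sparse partial Latin square on $A\times B$. Its
empty cells are the edges still uncolored. The symbols absent from the line
of $v$ are exactly the colors of $E_v$ still unused at $v$. In an empty
cell $uv$, forbid the symbols of $(P_2\cap E_u\cap E_v)\sm L(uv)$. By (iii),
Theorem~\ref{thm:known}(d) completes the coloring.
\end{proof}

\section{Almost identical lists}

\begin{proposition}\label{prop:I}
In Case I, $G$ is $L$-colorable.
\end{proposition}

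Take $\kappa\ll\sigma\ll\xi\ll\theta\ll\eta\ll\mu\ll\alpha$, with $\alpha$
as in Proposition~\ref{prop:completion}. Let $P$ be a set of
$p=\lfloor(1-\kappa)n\rfloor$ popular colors, and put $k=N-p$. We shall color
a sparse subgraph so that the remaining degrees and palettes match exactly.

Call $v$ \emph{tight} if
$\sum_c\min\{\lambda(v,c),1-\lambda(v,c)\}\le4\sigma n$, and \emph{loose}
otherwise.

\begin{lemma}[loose vertices]\label{lem:loose}
The edges at a loose vertex can be given distinct colors from their lists
even after any $\sigma n$ colors are deleted from each list.
\end{lemma}

\begin{proof}
Otherwise Hall's theorem gives a set $I$ of edges at $v$ whose reduced lists
have a union $D$ with $N-\sigma n\le|D|<|I|\le N$. Then
$\sum_{c\notin D}\lambda(v,c)\le2\sigma n$. Since $|D|<N$, also
$\sum_{c\in D}(1-\lambda(v,c))\le2\sigma n$. Thus $v$ is tight.
\end{proof}

Call $v$ \emph{typical} if
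$\sum_{c\in P}(1-\lambda(v,c))\le\sqrt\gamma\,n$. All but $2\sqrt\gamma\,n$
vertices are typical, and typical vertices are tight. Put
$B_v=\{c\in P:\lambda(v,c)<\xi\}$ for tight $v$, and $B_v=\varnothing$ for
loose $v$. The slots $(v,c)$ with $c\in B_v$ are \emph{bad}. Each color has
at most $\gamma n$ bad slots. Put
\[
 b_v=|B_v|,\qquad Y=\{v:b_v>n/500\}.
\]
Thus $|Y|=O(\gamma n)$, and no vertex of $Y$ is typical. A color with bad
slots has \emph{type 3} if they are all at vertices of $Y$. Otherwise it has
\emph{type 1} if it has one bad slot, and \emph{type 2} if it has more. Let
$w\le\gamma n^2$ be the number of bad slots, and $w_2$ the number of type 2.

\subsection{Covering bad slots}

An edge $uv$ is \emph{plain} if $|L(uv)\cap(B_u\cup B_v)|\le\xi n$. All but
$O(\sigma n/\xi)$ edges at each vertex are plain. A \emph{cover}, with tail
$v$ and head $u$, is a triple $(v,u,c)$ with $vu$ plain and
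$c\in B_v\cap L(vu)$. Its type is the type of $c$.

For each tail and type, form as many disjoint groups of
$\lfloor\theta n\rfloor$ covers as possible. Take second copies of the type
1 covers with typical tail. If there are $X$ of these, form from them
$x=\lfloor X/\lfloor\theta n\rfloor\rfloor$ further groups. For each $u$,
divide the grouped covers with head $u$ into as few \emph{bundles} of size
at most $\xi n$ as possible, keeping those with $c\in B_u$ apart from the
others. Two covers conflict if they share an edge, a slot or a bundle.

Each cover has $O(\xi n)$ conflicts. By Theorem~\ref{thm:known}(c), the
groups have pairwise nonconflicting representatives. Hold the last $x$
representatives in reserve. For each other representative $(v,u,c)$, color
$vu$ with $c$.

The number of colored covers with a given tail and type is $O(\xi/\theta)$
times the number of bad slots of that type at the tail. It is also
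$O(\sigma n/\theta)$. Similarly $x=O(\xi w/\theta)$. Because of the bundles,
$u$ is the head of $O(\gamma n/\xi)$ representatives, of which at most
$1+O(\gamma b_u/\xi)$ have a color in $B_u$. Let $f_v$ be the number of
colors of $B_v$ still unused at $v$. Then $f_v\ge0.9b_v-1$. Markov's
inequality, applied to each type, gives
\begin{equation}\label{eq:own}
 |B_v\sm L(uv)|\ge f_v\quad\text{for all but $4\theta n$ neighbors $u$ of $v$}.
\end{equation}

\subsection{Counting the spare colors}

A color of $P$ missing from a list is replaced there by a color outside
$P$. We now measure this gain. Put
\[
 o_v=\Bigl\lfloor\frac1{\theta n}\sum_{u\ne v}|B_u\cap B_v|\Bigr\rfloor,
 \qquad a_v=f_v-o_v,\qquad g(u,v)=|B_u\sm(L(uv)\cup B_v)|.
\]
Since $o_v\le\gamma b_v/\theta$, we have $a_v\ge0$ and
$o_v\le2\gamma a_v/\theta$. By \eqref{eq:own} and Markov's inequality, each
$u$ has $g(u,v)\ge a_u$ for all but $5\theta n$ neighbors $v$.

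Let $s$ be the largest integer such that at least $\mu n$ vertices have
$a_v\ge s$. Thus $s\le\gamma n/\mu$, and in particular $2s\le k$. Call $v$
\emph{high} if $a_v>s$, and \emph{low} otherwise. Fewer than $\mu n$
vertices are high, and they include $Y$. Let $h_v$ be the least nonnegative
integer such that
\[
 g(u,v)\ge\min\{a_u,s\}-h_v\quad\text{for all but $\eta n$ neighbors $u$ of $v$}.
\]
Then $h_v\le s$, and at most $5\theta n/\eta$ vertices have $h_v>0$. Define
\[
 i_v=\begin{cases}h_v,&v\text{ high},\\ \max\{h_v,o_v\},&v\text{ low},\end{cases}
 \qquad \pi_v=f_v-i_v.
\]
We have $0\le i_v\le s$ and $\pi_v\ge-s$, and low vertices have
$\pi_v\le a_v$. If $h_v=0$, then $\pi_v\ge a_v$ and
$i_v\le2\gamma s/\theta$. Since
$|L(uv)\sm P|\ge k+|B_v\sm L(uv)|+g(u,v)$, every $v$ satisfies
\begin{equation}\label{eq:spare}
 |L(uv)\sm P|\ge k+\pi_v+\min\{a_u,s\}
 \quad\text{for all but $2\eta n$ neighbors $u$}.
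\end{equation}
Call $uv$ \emph{good} if $|L(uv)\sm P|\ge k+\pi_u+\pi_v$. Applying
\eqref{eq:spare} to low $u$ shows that every vertex lies on at least
$(1-2\mu)n$ good edges.

If $u$ is typical and $uv$ is plain, then $b_u-g(u,v)$ is at most a sum of
three terms: the numbers of covers $(u,v,c)$ of types 1 and 2, and
$|B_u\cap B_v|$. Over all such pairs these terms sum to at most $X$,
$\xi nw_2$ and $\gamma nw_2$. Apply Markov's inequality at each $v$,
allowing $\eta n/4$ exceptions for each term. This gives
$\sum h_v\le\lfloor4X/(\eta n)\rfloor+O(\xi w_2/\eta)$. The sum of $o_v$
over low $v$ is at most $\gamma w_2/\theta$. Hence
\begin{equation}\label{eq:loss}
 \sum_vi_v\le x+O(\xi w_2/\theta).
\end{equation}

For $z\in Y$, put $\pi'_z=\lceil n/1000\rceil$ and $q_z=\pi_z-\pi'_z>0$.
Choose a set $R_z$ of $q_z$ unused colors of $B_z$, leaving out at least one
thousandth of the unused colors of type 2 in $B_z$. These colors will later
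be replaced at $z$ by colors outside $P$. For $v\notin Y$, put
$\pi'_v=\pi_v$ and $R_v=\varnothing$. The palette $E_v$ consists of the
colors of $(P\sm B_v)\cup R_v$ unused at $v$. With
$f'_v=f_v-|R_v|=\pi'_v+i_v$,
\begin{equation}\label{eq:degree}
 \text{the number of uncolored edges at $v$ is }|E_v|+k+f'_v.
\end{equation}
Call a color of $P$ \emph{odd} if it lies in an odd number of palettes, and
let $\omega$ be the number of odd colors. Put $U=\sum_v(\pi'_v-i_v)$.

\begin{lemma}[parity]\label{lem:parity}
We have $U\equiv\omega\pmod2$. After using some of the reserved covers, we
may assume that $U\ge\omega$, with the same parity and with
\eqref{eq:degree} still valid.
\end{lemma}

\begin{proof}
Let $z_c$ count the unused bad slots $(v,c)$ with $c\notin R_v$. Then $c$ is
odd exactly when $z_c$ is odd, and $\sum z_c=\sum f'_v=U+2\sum i_v$. This
gives the congruence.

Suppose that there are $t$ colors of type 2, with $w'$ bad slots outside
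$Y$. Then $t\le w'$ and $t\le w_2/2$. By the choice of the sets $R_z$,
\[
 \sum_cz_c-\omega\ge w'+\frac{w_2-w'}{1000}-t-O(\xi w_2/\theta)
 \ge\frac{w_2}{2000}-O(\xi w_2/\theta).
\]
With \eqref{eq:loss}, this gives $U\ge\omega-2x$.

Suppose that $U<\omega$. Then some $i_v$ is positive, so $s\ge1$ and
$w\ge\mu n$. Also $U\ge w/1000-O(\xi w/\theta)\ge w/2000$. Take
$(\omega-U)/2$ reserved covers $(v,u,c)$. Their colors are distinct and odd.
For each one, color $vu$ with $c$ and delete $c$ from $E_u$. Also delete
from $E_v$ an odd color that belongs to no reserved cover. Such a color
exists because at least $U$ odd colors remain, while $x=O(\xi w/\theta)$ and
the typical vertex $v$ misses only $O(\sqrt\gamma\,n)$ colors. Each step
preserves \eqref{eq:degree} and lowers $\omega$ by two.
\end{proof}

Next, whenever $v$ is tight and $c\in E_v\sm R_v$ has $\lambda(v,c)<1-\xi$,
give $c$ to an edge $vu$ with $u$ typical and $c\in E_u$. Delete $c$ from
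both palettes. Such slots have $\lambda(v,c)\ge\xi$. There are at most
$4\sigma n/\xi$ at each vertex and at most $\gamma n$ for each color. So
this can be done greedily, choosing no $u$ more than $\sqrt\gamma\,n$ times.
It changes neither \eqref{eq:degree} nor the set of odd colors.

\subsection{The ranked graph}

We construct a bipartite graph $H$ of uncolored edges, to be colored
outside $P$. For $\ell>-s$, call
\[
 \pi_v-\ell\qquad\text{and}\qquad\pi_v+k-1+\ell
\]
the $\ell$th \emph{front} and \emph{back} ranks of $v$. The $k-2s$ ranks
between these two families are its \emph{middle} ranks. An edge $uv$ with
the $\ell$th front rank at one end and the $\ell$th back rank at the other
has rank sum $k+\pi_u+\pi_v-1$. The same holds if it has the $j$th smallest
middle rank at one end and the $j$th largest at the other.
Lemma~\ref{lem:rank} permits this sum on a good edge. We shall fill all
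middle ranks, all front ranks with $-s<\ell\le\pi'_v$, and some back ranks.

The set $T=\{v\notin Y:\pi_v\ge s\}$ has at least $0.9\mu n$ vertices. Divide
$V(G)$ into two sides of size $n/2$, splitting $T$ evenly.

\emph{Skipped ranks.} For $-s<\ell\le0$, the vertices with $\pi_v<\ell$ have
no $\ell$th front rank to fill. Let equally many vertices on the opposite
side \emph{skip} their $\ell$th back rank. There are at most
$5\theta n/\eta$ skips for each $\ell$, and at most $\sum i_v=O(\theta ns/\eta)$
in all. We may therefore assign them to vertices with $h_v=0$, at most
$\lceil s/2\rceil$ to each. Let $i'_v$ be $i_v$ plus the number of skips at
$v$. Then $i'_v\le s$ and $\sum i'_v=O(\theta ns/\eta)$. Distributing
cyclically, we find sets $D_1,\dots,D_s$ of size at most $\mu n/20$ such that
$v$ lies in exactly $i'_v$ of them.

\emph{Required back ranks.} For $1\le\ell\le s$ and $v\in D_\ell$, fill the
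$\ell$th back rank of $v$ by an unused edge $vu$ satisfying the inequality in
\eqref{eq:spare}. Here $u$ is on the opposite side, and the vertices $u$ are
distinct for fixed $\ell$. If that side has at least $\mu n/6$ low vertices
with $\pi_u\ge\ell$, choose $u$ among them and use its $\ell$th front rank.
Otherwise that side has at least $\mu n/6$ high vertices of $T$. Choose $u$
among these and use its rank $s-\ell$, which is a front rank of positive
index. In both cases the choice can be made greedily, and \eqref{eq:spare}
shows that the rank sum is less than $|L(uv)\sm P|$.

\emph{Central ranks.} Use (H1) to fill the middle ranks by $k-2s$ perfect
matchings of unused good edges. In the same way, for $-s<\ell\le0$, match
the $\ell$th front ranks on each side to the unskipped $\ell$th back ranks
on the other.

\emph{Free front ranks.} Exactly $U$ front ranks with $1\le\ell\le\pi'_v$
are still empty. Label $\omega$ of them by the odd colors, once each. List
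the rest in order of $\ell$ and side, and label them in consecutive pairs by
the colors of $P$, taken cyclically. Each label occurs $O(\gamma n)$ times
in all, and at most three times for any one $\ell$ and side.

For each $\ell$ and side, match these ranks to $\ell$th back ranks of
opposite vertices $u\notin D_\ell$, where $D_\ell=\varnothing$ for $\ell>s$.
Use unused good edges, require the label to lie in $E_u$, and then delete
it from $E_u$. There are enough vertices $u$. Indeed, either the vertices of
$D_\ell$ have used up equally many $\ell$th front ranks, or the side has at
most $2\mu n$ such ranks. Throughout, each vertex has at most $n/400$ used
edges and misses at most $n/400$ colors of $P$, and each color is missing
from $O(\gamma n)$ palettes. Thus (H1) applies. It is needed only for the
$O(\gamma n)$ matchings with more than $n/4$ edges. Choose the others
greedily, avoiding vertices that have received $\sqrt\gamma\,n$ labels.

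This completes $H$. The degree of $v$ in $H$ is $k+\pi'_v+i_v=k+f'_v$ plus
the number of labels it received. By \eqref{eq:degree}, once $H$ is colored,
\begin{equation}\label{eq:balanced}
 \text{$v$ has $|E_v|$ uncolored edges, and no color is odd.}
\end{equation}

For $z\in Y$, the ranks $0,\dots,q_z-1$ are empty. Fill them by auxiliary
pendant edges, having rank zero at their leaves and list
$\{c\notin P:\lambda(z,c)\ge1-\xi\}$. As $z$ is tight, this list has at least
$k+b_z-4\sigma n/\xi\ge q_z+n/2000$ colors. Apply Lemma~\ref{lem:rank}, with
lists $L(e)\sm P$ on $H$. Withhold a color from the pendant edges if the
uncolored edges of $H$ containing it include a matching of size $n/100$. Such
a color goes to at least $n/200$ of the $O(\kappa n^2)$ edges of $H$, so only
$O(\kappa n)$ colors are withheld.

Thus $H$ is colored. The pendant edges give each $z\in Y$ a set $Q_z$ of
$|R_z|$ colors outside $P$. Each $c\in Q_z$ is unused at $z$, has
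$\lambda(z,c)\ge1-\xi$, and appears on fewer than $n/100$ edges. Put
$Q_v=\varnothing$ for $v\notin Y$.

\subsection{The exceptional vertices}

\begin{proof}[Proof of Proposition~\ref{prop:I}]
At this point a typical or loose vertex has at most $2\kappa n$ colored
edges, and its palette misses at most $\kappa n$ colors of $P$. Let $Z$
consist of the vertices that are not typical, with one more vertex if
necessary to make $|Z|$ even.

To \emph{finish} an edge $uv$ with $c\in E_u\cap E_v$ means to delete $c$
from both palettes and to color $uv$ either with $c$ or with a color outside
$P$. This preserves \eqref{eq:balanced}. We keep $R_v\subseteq E_v$, keep
$Q_v$ unused at $v$, and maintain $|Q_v|=|R_v|$ by discarding colors of $Q_v$
when necessary.

First finish the following edges:
\begin{itemize}[nosep]
\item edges within $Z$;
\item edges at a tight $z\in Z$ whose lists miss at least $n/10$ colors with
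$\lambda(z,c)\ge1-\xi$;
\item edges outside $Z$ whose lists miss at least $\gamma^{1/4}n$ colors of $P$.
\end{itemize}
There are $O(\sigma n)$ such edges at each vertex, and $O(\gamma^{1/4}n)$ at
each loose vertex or vertex outside $Z$. We forbid colors already used
$\gamma^{1/8}n$ times in this step, in either role.

If $L(uv)\cap E_u\cap E_v$ contains a permitted color, use it. Otherwise
$L(uv)$ has at least $0.9n$ permitted colors outside $P$ that are unused at
$u$ and $v$. If possible, choose one, say $a$, that lies in at most one of
$Q_u,Q_v$, and in neither set if that set has size less than $n/5$. Take
$c\in E_u\cap E_v$, with $c\in R_u$ if $a\in Q_u$ and $c\in R_v$ if
$a\in Q_v$. If there is no such $a$, then $|Q_u|,|Q_v|\ge0.9n$. In that case
take any of the available colors $a$, and take $c\in R_u\cap R_v$.

Next consider each tight $z\in Z$ in turn. Fix a bijection $c\mapsto c^*$
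from $R_z$ to $Q_z$, and put $c^*=c$ on $E_z\sm R_z$. Join an uncolored edge
$zu$ to $c\in E_z$ if $c\in E_u$, $c^*\in L(zu)$, and $c^*$ is unused at $u$.
The parts of this bipartite graph have equal size, at least $0.99n$. Each
edge has at most $n/10+O(\kappa n)$ nonneighbors, and each color has at most
$n/50+O(\xi n)$. By (H1), all edges at $z$ can be finished.

For a loose $z$, set aside $\sigma n/2$ colors of $E_z$. By
Lemma~\ref{lem:loose}, color its remaining edges $zu$ while avoiding these
colors, the colors used at $z$ or $u$, and $P\sm(E_z\cap E_u)$. Edges colored
from $P$ are finished with their own colors. The other edges are as numerous
as the colors left in $E_z$, so there are at least $\sigma n/2$ of them.
Each $E_u$ misses $O(\kappa n)$ colors, and each color is missing from
$O(\kappa n)$ palettes. Hence (H1) matches the edges $zu$ to colors in
$E_z\cap E_u$ and finishes them.

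We have $p\le n-|Z|$. The uncolored part of $G-Z$, with lists
$L(uv)\cap E_u\cap E_v$, now satisfies Proposition~\ref{prop:completion}.
\end{proof}

\section{Lists with slack}

\begin{proposition}\label{prop:II}
In Case II, $G$ is $L$-colorable.
\end{proposition}

Take
$\eps\ll\omega\ll\rho_0\ll\psi\ll\tau_0\ll\delta_0\ll\sigma\ll\zeta\ll\beta$.
Put
\[
 D_v=\{c:\lambda(v,c)\ge1-\delta_0\},\qquad \df(v)=\max\{0,N-|D_v|\}.
\]
Among the numbers $\tau_0\omega^j$, $0\le j\le1/\omega$, choose $\tau$ so that
at most $\omega n$ vertices have $\omega\tau n<\df(v)\le\tau n$. Put
\[
 K=2\omega\tau n,\qquad\rho=\rho_0\tau,\qquad b=(1+\sigma^4)\rho n.
\]
We may assume that $1/\rho$ is an integer. The plan is to find a set $S$ of
vertices with slack, and to finish all other vertices on edges to $S$.

\subsection{The source of slack}

Given a set of \emph{available} tokens, define weights $\Delta(e,c)$ as
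follows. Put $\zeta/n$ on each available light token. For each mixed color
$c$, consider all walks $wuvw'$ with $u,v\in H_c$ and $w,w'\notin H_c$ whose
three tokens of color $c$ are available. For each walk, add $\zeta/n^3$ on
$wu$ and $vw'$, and subtract $\zeta/n^3$ on $uv$. Write $\Delta(e)$,
$\Delta(v,c)$ and $\Delta(v)$ for the total weight on an edge, a slot and a
vertex. Then $|\Delta(e,c)|=O(\zeta/n)$, and
\[
 \Delta(v,c)=0\quad(v\in H_c),\qquad
 0\le\Delta(v,c)=O(\zeta)\quad(v\notin H_c).
\]

Suppose first that all tokens are available. Each mixed color has at least
$\gamma^4n^4/8$ such walks, so Case II gives
$\sum_v\Delta(v)\ge\beta\gamma^4\zeta n^2/10$. As $\Delta(v)=O(\zeta n)$, at
least $\sigma n$ vertices have $\Delta(v)\ge4\sigma n$. Choose a set $S$ of
these, with $\sigma n/2\le|S|\le\sigma n$ and $|S|$ an even multiple of $b$.
Put $T=\{v\notin S:\df(v)\le\tau n\}$. Then $\sum_{v\in T}\df(v)\le Kn$.

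\begin{lemma}[removing deficiencies]\label{lem:deficiency}
There is a partial coloring of $G-S$, with $K_v$ colored edges at $v$, such
that $\sum K_v\le2Kn$ and the following conditions hold. If $v\notin T$,
then $K_v\le31K$. If $v\in T$, then $K_v\le2\tau n$ and at least $N-K_v$
colors of $D_v$ are unused at $v$.
\end{lemma}

\begin{proof}
Split $V(G)\sm S$ into equal halves. For each $r\ge0$ and each half, match
its vertices $v\in T$ with $\df(v)>r$ into the other half, using new edges.
Call these vertices heads and their partners tails. If there are more than
$n/10$ heads, use (H1); this occurs at most $10K$ times. Otherwise proceed
greedily, avoiding vertices that have been tails $20K$ times. The degree
bounds follow.

Give an edge chosen for $r$ the rank $r$ at its tail and $N-1-r$ at its head.
At $v\in T$, fill the other $N-K_v$ ranks in $\{0,\dots,N-1\}$ by auxiliary
pendant edges with list $D_v$ and rank zero at the leaf. These ranks are less
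than $N-\df(v)\le|D_v|$. Apply Lemma~\ref{lem:rank} and delete the pendant
edges.
\end{proof}

\subsection{Coloring the unreserved edges}

Partition $S$ randomly into \emph{blocks} of size $b$, and assign each
$u\notin S$ to a random block. The vertices assigned to one block form its
\emph{team}. By concentration, teams have $O(b/\sigma)$ members. Moreover,
if $c\in D_u$, then all but $O(\delta_0b/\sigma)$ vertices in the block or
team of $u$ are joined to $u$ by an uncolored edge containing $c$.

For $u\notin S$, \emph{reserve}
\[
 m_u=\lceil(1+\psi)\rho(N-K_u)\rceil
\]
edges from $u$ to its block. This omits between $\sigma^4b/2$ and
$2\sigma^4b$ vertices of the block. We may therefore ensure that each of
these edges misses at most $\sqrt{\delta_0}\,n$ colors of $D_u$. Put $m_u=0$
for $u\in S$. The uncolored edges that are not reserved are \emph{active}.

On each active edge $e=uv$, make available exactly $N-K_u-K_v$ colors that
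are unused at both ends. Define $\Delta$ from these tokens. Only
$O((\tau+\rho/\sigma)n^2)$ tokens at each vertex are unavailable, so we still
have $\Delta(w)\ge3\sigma n$ for $w\in S$. On available tokens put
\[
 x(e,c)=\frac{1-\Delta(e)}{N-K_u-K_v}+\Delta(e,c).
\]
These weights lie between $0$ and $2/n$ and sum to one on each active edge.
The first term, summed over all active edges at $u$, is at most
$(N-K_u-m_u-\Delta(u))/(N-K_u)+O(K/n)$. If $c\notin D_u$, the edges lacking
$c$ contribute at least $0.8(1-\lambda(u,c))$ to this sum. Finally,
$\Delta(u,c)=O(\zeta)$, and it vanishes unless $1-\lambda(u,c)\ge\delta$.
Hence
\begin{equation}\label{eq:load}
 \sum_{e\ni u}x(e,c)\le1-\frac{m_u+\Delta(u)}{N-K_u}
 -\frac{\delta_0}4\,\mathbf 1_{c\notin D_u}+O(K/n).
\end{equation}

Assign every color, and every vertex outside $S$, independently to one of
$1/\rho$ \emph{classes}. \emph{Protect} the slot $(u,c)$ when $u$ and $c$
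have the same class. For $u\in T$, choose a set $R_u$ of
$\lfloor(1-\psi)\rho(N-K_u)\rfloor$ unused colors of $D_u$ in the class of
$u$; these exist by concentration. Then, independently, protect each slot at
$S$ with probability $\sigma$. Also protect each slot $(u,c)$ with
$u\notin S\cup T$ and $c\notin D_u$ with probability $\delta_0/8$.

Let $s(e,c)\ge1/2$ be the probability, given the vertex classes, that both
slots of $(e,c)$ are unprotected. Put $D=n/10$. Keep each available token
with two unprotected slots independently with probability $Dx(e,c)/s(e,c)$.
Given the vertex classes, an active edge keeps $D$ tokens in expectation,
and the choices for different colors are independent.

Now fix an unprotected slot $(u,c)$, and condition on the classes of the
colors and of $u$. The choices for different neighbors are independent. The
expected number of kept tokens at the slot is $D\sum_{e\ni u}x(e,c)$ divided
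by the probability that $(u,c)$ is unprotected. When both ends are outside
$S$, this uses the identity
\[
 \frac{\rho}{1-\rho}+\frac{1-2\rho}{1-2\rho}=\frac1{1-\rho},
\]
whose two terms correspond to equal and unequal vertex classes. By
\eqref{eq:load} and $K/n\ll\rho\psi$, the expectation is at most
$(1-\rho\psi/2)D$. Concentration and Theorem~\ref{thm:known}(b) now color all
active edges without using a protected slot.

Concentration also gives the following properties, for all $u\in T$.
\begin{enumerate}[label=(P\arabic*),nosep]
\item Each team has $O(\rho b/\sigma)$ members in each class. Each reserved
edge at $u$ misses at most $2\sqrt{\delta_0}\,b$ colors of $R_u$.
\item Each color is protected at at least $0.9\sigma b$ vertices of each
block. At each vertex of the block of $u$, at least $0.9\sigma b$ colors of
$R_u$ are protected.
\item Any $\sigma b/2$ vertices of that block and any $\sigma b/2$ colors of
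$R_u$ form at least $\sigma^3b^2/8$ protected slots.
\item Each reserved edge $vw$ with $v\notin S\cup T$ has at least
$\delta_0\sigma\tau n/20$ colors that are unused and protected at both ends.
\end{enumerate}
For (P4), note that $L(vw)$ has at least $\df(v)>\tau n$ colors outside
$D_v$, while $K_v\le31K$ and $K_w=0$.

\subsection{Coloring the reserved edges}

\begin{proof}[Proof of Proposition~\ref{prop:II}]
Let $u\in T$. By Lemma~\ref{lem:deficiency}, the number of unused colors of
$D_u$ is at least $m_u$ plus the number of active edges at $u$ colored
outside $D_u$. Designate $m_u-|R_u|\le3\psi b$ of these unused colors, outside
$R_u$, as the \emph{extras} of $u$.

We first arrange that each color is an extra for fewer than $\sigma b/10$
members of each team. Let $t_c$ count these members in a fixed team, and
call $c$ \emph{busy} if $t_c\ge\sigma b/20$. There are $O(\psi b/\sigma^2)$
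busy colors. Suppose that $t_c\ge\sigma b/10$, and let $X$ be the set of
members with extra $c$.

If some $u\in X$ has an unused color of $D_u\sm R_u$ that is neither busy
nor designated, designate it in place of $c$. Otherwise each $u\in X$ has
only $O(\psi b/\sigma^2)$ active edges whose color is busy or outside $D_u$.
All but $O(\delta_0b/\sigma)$ other members of $X$ are joined to $u$ by active
edges containing $c$. So some active edge $uu'$ in $X$ contains $c$ and has a
color $c'\in D_u\cap D_{u'}$ that is not busy. Recolor it with $c$, and make
$c'$ an extra of $u$ and $u'$ in place of $c$. Either operation decreases
$\sum t_c^2$, so the process ends.

Now place each extra $c$ of each $u\in T$ on a reserved edge $uw$ containing
$c$, with $(w,c)$ protected and unused. By (P2) there are always at least
$\sigma b/2$ choices. Choose the vertex $w$ that has received the fewest
extras. Each $w$ then receives $O(\psi b/\sigma^2)$ of them.

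Consider each $u\in T$ in turn. Join its remaining reserved edges $uw$ to the
colors $c\in R_u$ such that $(w,c)$ is protected, $c\in L(uw)$, and $c$ is
unused at $w$. The two parts have equal size. By (P1), the last two
conditions exclude at most $\sigma^3b/10$ colors for each $w$. They exclude
at most $\sigma b/5$ vertices for each $c$. Hence (P2) and (P3) show that
(H2) applies with $t=\sigma b/2$. This colors all edges at $T$.

Finally, each vertex lies on $O(b/\sigma)$ reserved edges. Since
$\rho_0\ll\delta_0$, property (P4) lets us color the remaining ones greedily.
\end{proof}

\section{Lists with stars}

\begin{proposition}\label{prop:III}
In Case III, $G$ is $L$-colorable.
\end{proposition}

Take $\gamma\ll\sigma\ll\nu\ll\kappa$. Let $P$ be the set of all popular
colors, and put $p=|P|$ and $y=(N-p)/2\ge\kappa n/3$. A color outside $P$ is
\emph{sparse} if at most $2\gamma n$ vertices have $\lambda(v,c)\ge\nu$, and
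\emph{intermediate} otherwise. An intermediate color is mixed or has at
least $\gamma\nu n^2/5$ light tokens. So there are at most $\delta n$
intermediate colors. Let $P_v$ and $Q_v$ be the sets of popular and sparse
colors, respectively, with $\lambda(v,c)\ge\nu$.

\subsection{The structure of the lists}

A sparse slot with $\nu\le\lambda(v,c)\le1-\delta$ lies in at least $\nu n/2$
light tokens, so there are at most $\delta n^2$ such slots. There are at most
$2n^2$ slots with $\lambda(v,c)>1-\delta$. A token of a sparse color outside
$Q_u\cup Q_v$ is light, and each color lies in at most $2\gamma n$ sets $Q_v$.
Therefore
\[
 \sum_{uv\in E(G)}\bigl(|L(uv)\triangle(P\cup Q_u\cup Q_v)|+|Q_u\cap Q_v|\bigr)
 =O(\gamma n^3).
\]
It follows that $\sum_{u,v}\bigl||Q_u|+|Q_v|-2y\bigr|=O(\gamma n^3)$. Averaging
over triples of vertices gives $\sum_v\bigl||Q_v|-y\bigr|=O(\gamma n^2)$.

Call $v$ \emph{ordinary} if $\bigl||Q_v|-y\bigr|\le\sigma n/10$. Call $v$
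\emph{structured} if there is a set $D$, with $|D|\le N-y+3\sigma n$, such
that all but $5\sigma n$ neighbors $u$ are ordinary and satisfy
$|L(uv)\sm(D\cup Q_u)|\le5\sigma n$. Taking $D=P\cup Q_v$ shows that all but
$\sqrt\gamma\,n$ vertices are both ordinary and structured. Let $U$ be the
set of structured vertices, and put $Z=V(G)\sm U$.

\begin{lemma}[unstructured vertices]\label{lem:unstructured}
Let $z\in Z$, and let $F_u$ be sets of at most $\sigma n/10$ colors. Then at
least $N-y+\sigma n$ edges $zu$, with $u$ ordinary, can be given distinct
colors from the lists $L(zu)\sm(Q_u\cup F_u)$.
\end{lemma}

\begin{proof}
Otherwise K\"onig's theorem gives a set $X$ of neighbors and a set $D$ of
colors, with $|X|+|D|<N-y+\sigma n$, such that $D$ contains the reduced list
of every ordinary neighbor outside $X$. There is such a neighbor, so
$|D|\ge N-y-\sigma n/5$ and $|X|\le2\sigma n$. Then $z$ is structured.
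\end{proof}

Let $v\in U$, with associated set $D$. Since lists have size $N$, we have
$|D|=N-y+O(\sigma n)$, and all but $O(\sigma n)$ edges $vu$ contain all but
$O(\sigma n)$ colors of $D\cup Q_u$. Thus
$\sum_{c\in D}(1-\lambda(v,c))=O(\sigma n)$, and only $O(\sigma n^2)$ tokens
$(vu,c)$ have $c\notin D\cup Q_u$. As each color lies in at most $2\gamma n$
sets $Q_u$, only $O(\sigma n/\nu)$ colors outside $D$ have
$\lambda(v,c)\ge\nu$. Hence the palette $D_v=P_v\cup Q_v$ satisfies
\begin{equation}\label{eq:palette}
 |D_v|=N-y+O(\sigma n/\nu),\qquad\sum_{c\in D_v}(1-\lambda(v,c))=O(\sigma n/\nu).
\end{equation}

\subsection{The exact count}

We delete colors from the palettes $D_v$ as they are used. If $c$ lies in
$n_c$ palettes of vertices of $U$, define
\[
 \val=\sum_{c\in P}\lfloor n_c/2\rfloor+\sum_{c\text{ sparse}}n_c.
\]

\begin{lemma}[enough capacity]\label{lem:capacity}
We can color all edges at $Z$, and $O(\sqrt\sigma\,n)$ edges at each vertex of
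$U$, so that $\val$ is at least the number of uncolored edges. Each palette
loses $O(\sqrt\sigma\,n)$ colors, and each color remaining in a palette has
been used at no more than $\nu n/3$ vertices.
\end{lemma}

\begin{proof}
Give each token of $G[U]$ weight $1/N$, so that the total weight is
$e(G[U])$. For $c\in P$, let $z_c$ count the vertices $v\in U$ with
$c\notin P_v$. A token $(uv,c)$ of $G[U]$ is \emph{special} if $c$ is sparse
and outside $Q_u\cup Q_v$, or if $c\in P$, $z_c=1$ and $c\notin P_u\cap P_v$.
The total special weight is $W=O(\beta n^2)$. By the preceding paragraph on
structured vertices, the special weight at each vertex is $O(\sigma n)$.

\emph{Special tokens.} Call an edge \emph{dense} if its special weight is at
least $1/2$. Color the other edges greedily by special tokens, allowing at
most $\sqrt\sigma\,n$ colored edges at a vertex. Stop when $2W$ edges are
colored or no edge can be added. Discard from all palettes each sparse color
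used at least $\nu n/8$ times.

Charge to each colored edge the weight of its intermediate tokens, at most
$2\delta$, and its share of the discarded slots, at most $16\gamma/\nu$. If we
stopped at $2W$ edges, spread the weight $W$ over them as well. Otherwise,
every special token on a nondense edge shares its edge or a slot with a
colored edge, or has an end at which the degree bound is attained. This
weight can be charged at a rate of at most $1/2+2\nu+O(\sqrt\sigma)$ per
colored edge. In either case each edge is charged less than one.

There are $O(\sigma n)$ dense edges at each vertex, and at most $2W$ in all.
Color them greedily by special tokens, avoiding colors already used
$\nu n/8$ times. Each pays for all of its own weight.

\emph{Intermediate colors.} By Theorem~\ref{thm:known}(e), we can assign
distinct random factors of a one-factorization of $G$ to the intermediate
colors. Give each color to the uncolored edges of its factor that lie in $U$
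and contain it. Choose an outcome coloring at least the expected number of
edges, which is the intermediate weight on uncolored edges. So far
$O(\delta n^2)$ edges have been colored. Their number is at least the total
special and intermediate weight plus the number of discarded slots.

\emph{Edges at $Z$.} Let $U_0$ be the set of vertices with at least
$\sigma n/100$ colored edges, so that $|U_0|\le\sqrt\gamma\,n$. Choose a set
$X\subseteq U\sm U_0$ of size $\sigma n/20$. Color the edges from $Z$ to
$Z\cup U_0$ greedily. For each $z\in Z$ in turn, apply
Lemma~\ref{lem:unstructured} to color at least $N-y+0.9\sigma n$ edges $zu$
with $u\in U\sm(U_0\cup X)$, using colors outside $Q_u$. Color its other edges
to $U\sm X$ greedily, which is possible because its edges to $X$ are still
uncolored.

Each edge from $z$ to $X$ now has at least $d_X(z)\ge|Z|$ colors unused at
$z$. Color these edges by Theorem~\ref{thm:known}(a), and uncolor any earlier
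edge that conflicts with them at $X$. Altogether, the number of sparse slots
deleted in this step plus the number of edges uncolored is at most
$|Z|(y-\sigma n/2)$.

\emph{The comparison.} For $c\in P$, we now have
$\lfloor n_c/2\rfloor\ge\lfloor(n-z_c)/2\rfloor-|Z|$. This remains true if $c$
was used on a special token, since then $z_c=1$. For any vertex set $I$,
regularity gives $e(G-I)=N(n/2-|I|)+e(G[I])$. Take $I$ to be $Z$ together
with the $z_c\le\gamma n$ vertices counted by $z_c$. For $z_c\ge2$, the tokens
of color $c$ at these vertices have weight at most $\nu z_c$, and
$\lceil z_c/2\rceil\le2z_c/3$. For every value of $z_c$, it follows that the
nonspecial tokens of color $c$ have weight at most
\[
 \lfloor(n-z_c)/2\rfloor-|Z|+|Z|^2/N.
\]
The nonspecial sparse tokens have weight at most
\[
 \sum_{v\in U}|Q_v|\Bigl(1-\frac{d_Z(v)}N\Bigr)
 \le\sum_{v\in U}|Q_v|-|Z|(y-\sigma n/5).
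\]
Adding these bounds, we find that $\val$ exceeds the number of uncolored
edges by at least
\[
 |Z|(y-\sigma n/5)-|Z|(y-\sigma n/2)-|Z|^2\ge0.\qedhere
\]
\end{proof}

\subsection{Using the capacity}

\begin{proof}[Proof of Proposition~\ref{prop:III}]
Start from Lemma~\ref{lem:capacity}. Coloring an edge $uv$ with a color
outside $Q_u\cap Q_v$ lowers $\val$ by at most one, and so preserves the
inequality of that lemma. We make two rounds of such moves.

First use up every slot with $c\in D_v$ and $\lambda(v,c)<1-\nu$. By
\eqref{eq:palette} there are $O(\sigma n/\nu^2)$ at each vertex, and each has
$\lambda(v,c)\ge\nu$. Choose the edges greedily, taking no vertex as the other
end more than $\sqrt\sigma\,n$ times. Second, color each edge $uv$ whose list
misses more than $\nu n$ colors of $Q_u$ or of $Q_v$, or which has
$|Q_u\cap Q_v|>\nu n$. There are $O(\sigma n/\nu^2)$ such edges at each
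vertex. By \eqref{eq:palette}, each has at least $y/2$ colors outside
$Q_u\cap Q_v$. So we can do this greedily, using each color at most $\nu n$
times. From now on $P_v$ and $Q_v$ denote the two parts of the current
palette $D_v$.

\emph{Popular colors.} Take a one-factorization of $K_n$. Choose $n-1-p$ of
its factors at random, orient their edges at random, and call their union
$F$. Assign the other factors $M_c$ to the colors $c\in P$. By concentration,
all outdegrees in $F$ are $y+O(\nu n)$. Moreover, for all distinct $x,x'$ and
all $c$, there are at least $\kappa^2n/50$ directed paths $x\to a\to x'$ in
$F$, and at least $\kappa^2n/50$ edges $aa'\in M_c$ with $xa,x'a'\in F$.

Identify the vertices of $K_n$ with those of $G$ by a random bijection. Give
$c$ to each uncolored edge of $G[U]$ in $M_c$ that has $c$ in its list and in
both palettes. By concentration, each $c\in P$ remains in $O(\nu n)$
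palettes, and each palette retains $O(\nu n)$ colors of $P$. While $c$
remains at two vertices $x,x'$, uncolor a suitable edge $aa'\in M_c$ of color
$c$, and give $c$ to the edges $xa,x'a'\in F$. We can do this greedily with
each vertex in $O(\sqrt\nu\,n)$ switches, since only $O(\sqrt\nu\,n)$ of the
$\kappa^2n/50$ candidates are ever illegal.

Each $c\in P$ has now colored $\lfloor n_c/2\rfloor$ further edges. Hence the
uncolored graph $H$ satisfies
\begin{equation}\label{eq:stars}
 e(H)\le\sum_{v\in U}|Q_v|,\qquad d_H(v)=y+|Q_v|+O(\sqrt\nu\,n),
\end{equation}
where the second relation follows from \eqref{eq:palette}.

\emph{An orientation.} All but $O(\sqrt\nu\,n)$ edges of $F$ at each
$v\in U$ belong to $H$. Thus $v$ lies on $|Q_v|-y+O(\sqrt\nu\,n)$ edges of
$H-F$, which is $O(\sqrt\nu\,n)$ if $v$ is ordinary. Orient $H-F$ so that each
edge with exactly one ordinary end points to that end. The outdegree of each
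$v$ in $H$ is then $|Q_v|+O(\sqrt\nu\,n)$.

If the outdegree of $x$ exceeds $|Q_x|$, then by \eqref{eq:stars} some $x'$
has outdegree less than $|Q_{x'}|$. Reverse a path $x\to a\to x'$ of
previously unreversed edges in $F\cap H$, choosing no middle vertex more than
$\nu^{1/4}n$ times. After repeating this and shrinking the sets $Q_v$, we may
assume that every $v$ has outdegree $|Q_v|\ge y/2$.

\emph{Sparse colors.} It remains to assign $Q_v$ bijectively to the edges
$v\to u$, for every $v$. On such an edge we forbid the colors outside its
list, those in $Q_u$, and those already used at $u$. A color of $Q_v$ is
always forbidden on only $O(\nu n)$ of these edges.

Call an uncolored edge $v\to u$ \emph{urgent} once $\nu n$ colors of $Q_v$ have
appeared on edges entering $u$. Each color lies in at most $2\gamma n$ sets
$Q_w$. By double counting, only $O(\gamma n/\nu)$ edges entering or leaving
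any vertex ever become urgent. Treat the vertices one at a time, and after
each vertex color urgent edges until none is left. Treating a vertex adds at
most one color at each other vertex. So every uncolored edge, urgent or not,
always has $O(\nu n)$ forbidden colors. Urgent edges can therefore be colored
greedily, and (H1) colors the remaining edges leaving each vertex when its
turn comes.
\end{proof}

\section{Regular graphs of odd order}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For even $n$, Propositions~\ref{prop:I}, \ref{prop:II} and~\ref{prop:III}
cover all assignments of lists of size $N$. Hence
$N\le\chi'(G)\le\chi'_\ell(G)\le N$.

Let $n$ be odd. Then $N$ is even, and $\chi'(G)\ge N+1$ because $G$ has no
perfect matching. The complement of $G$ is $(n-1-N)$-regular, so each of its
maximal matchings has at least $(n-1-N)/2$ edges. Add to $G$ a matching of
exactly that size from the complement. Join a new vertex to the $N+1$
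vertices that this matching misses. The resulting graph is $(N+1)$-regular
and has even order $n+1$, and $N+1\ge(1-\eps)(n+1)$. The even case gives
$\chi'_\ell(G)\le N+1$.
\end{proof}

Theorem~\ref{thm:complete} is the case $N=n-1$.

\section*{Conclusion}

Together with the theorem of H\"aggkvist and Janssen, Theorem~\ref{thm:complete}
proves the List Edge-Coloring Conjecture for all but finitely many complete
graphs. Theorem~\ref{thm:main} extends this to all large regular graphs that
are close to complete.

The even orders below $n_0$ are not settled here. Neither is the online
conjecture, since our choices depend on knowing all the lists in advance. For
the same reason the proof says nothing about the signed one-factorization
count of \cite{Jafari}, whose nonvanishing at every even order would resolve
both questions.

\end{document}
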